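\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sum Rules and Exact Norms of Singular Integral Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using sum rules for fractional powers of analytic functions, we determine the $L^p$ norm of $aP+bQ$ for all complex $a,b$ and all $1<p<\infty$, where $P$ and $Q$ are the analytic and co-analytic projections. The norm is the supremum of an elementary function of six real variables. We also find the essential norm when the coefficients are piecewise continuous and the space has a power weight. The norm can exceed that of the Mellin symbol. For real $a,b$ with $ab\le0$, we evaluate it in closed form.
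\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the Hilbert transform, and let $P,Q$ be the associated projections:
\[
(H\psi)(x)=\frac1\pi\,\mathrm{p.v.}\!\int_{\R}\frac{\psi(t)\,dt}{x-t},\qquad P=\frac{I+iH}2,\qquad Q=\frac{I-iH}2 .
\]
Throughout, $1<p<\infty$ and $-1<\beta<p-1$, so these operators are bounded on the complex space $L^p_\beta:=L^p(\R,|x|^\beta dx)$. The operators $aP+bQ$, and their counterparts on the unit circle $\T$, are the basic objects in the theory of one-dimensional singular integral equations \cite{GKbook}.

The search for their exact norms goes back to Gohberg and Krupnik in 1968 \cite{GK}; see the survey \cite{Krupnik}. For $p=2$, Hilbert space methods are available \cite{FKM,GKbook}. For $p\ne2$ and constant coefficients, the norm is known in three cases:
\begin{itemize}
\item for $a=-b$, by Pichorides \cite{Pichorides} and Cole (see \cite{Gamelin}), with power weights added by Verbitsky and Krupnik (see \cite{Krupnik});
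\item for $ab=0$, by Hollenbeck and Verbitsky \cite{HV};
\item for $|a|=|b|$, that is, for multiples of real combinations of $I$ and $H$, by Hollenbeck, Kalton and Verbitsky \cite{HKV}.
\end{itemize}
Real combinations have since been treated for martingales \cite{DGZ} and in the noncommutative setting \cite{Long}. In all three cases the norm is approached on functions with one power singularity, so it can be read off from a $2\times2$ Mellin symbol. As far as we know, the following two problems have otherwise remained open for $p\neq2$.

\begin{problem}[Constant coefficients]\label{prob:1}
Find the norm of $aP+bQ$ on $L^p$ for arbitrary $a,b\in\C$.
\end{problem}

\begin{problem}[Piecewise continuous coefficients]\label{prob:2}
Find the essential norm of $aP+bQ$ on $L^p(\T)$ with a power weight, when $a$ and $b$ are piecewise continuous.
\end{problem}

We solve both with sum rules that resemble those of Zhou \cite{Zhou}, who proved conjectures on Bessel moments as follows. The Hardy--Poincar\'e--Bertrand formula turns a product of two Hilbert pairs into a new Hilbert pair. The integer powers of this product form a ``Hilbert ladder'', and the vanishing moments of the ladder give linear relations among integrals that need not be evaluated separately. We start from the product $P\psi\cdot\overline{Q\psi}$ and take the fractional power $p/2$. The resulting sum rules with three terms turn out to determine the norm.

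In \S\ref{sec:tools} we construct test functions for these sum rules and prove an inequality that replaces them when the fractional power is multivalued. In \S\ref{subsec:norms} we solve Problems \ref{prob:1} and \ref{prob:2}. The answer to the first is
\begin{equation}\label{eq:main}
\|aP+bQ\|_{L^p\to L^p}^p=\sup\frac{\sum_{j=1}^3m_j\,|ae^{\eta_j}+be^{-\eta_j}|^p}{\sum_{j=1}^3m_j\,|e^{\eta_j}+e^{-\eta_j}|^p},
\end{equation}
where $m_j\ge0$ and $\eta_j\in\C$, and the angles $\phi_j=p\IM\eta_j$ satisfy
\begin{equation}\label{eq:balanced}
\phi_1\le\phi_2\le\phi_3\le\phi_1+2\pi,\qquad m_1e^{i\phi_1}+m_2e^{i\phi_2}+m_3e^{i\phi_3}=0 .
\end{equation}
In \S\ref{subsec:two} we show that all three terms are needed in general, so the symbol does not give the norm. We also prove the closed formula
\begin{equation}\label{eq:closed}
\|\mu I+iH\|_{L^p\to L^p}=\csc\frac\pi p+\sqrt{\cot^2\frac\pi p+\mu^2},\qquad -1\le\mu\le1,
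\end{equation}
whose cases $\mu=0$ and $\mu=1$ are the theorems of Pichorides--Cole and of Hollenbeck--Verbitsky.

\section{Sum rules for fractional powers}\label{sec:tools}

\subsection{Three facts about Hilbert transforms}
We use the following standard consequences of the formulae of Cauchy and Plemelj. Call an analytic function in the upper or lower half-plane \emph{tame} if it continues analytically across $\R$ except at finitely many points $x_k$, where it is $O(|z-x_k|^{\eps-1})$, and if it is $O(|z|^{-\eps})$ at infinity, for some $\eps>0$.

\begin{enumerate}
\item[(H1)] \textbf{Boundary values.} If $\Xi$ is tame in the upper half-plane, with boundary values in $L^p_\beta$, then $P\Xi=\Xi$. In the lower half-plane, $Q\Xi=\Xi$.
\item[(H2)] \textbf{Product rule.} For $\psi\in C_c^\infty(\R)$, put $\mathcal C(z)=\frac1{2\pi i}\int_\R\frac{\psi(t)\,dt}{t-z}$. Then $F(z):=-\mathcal C(z)\overline{\mathcal C(\bar z)}$ is analytic in the upper half-plane, continuous up to $\R$, and $O((1+|z|)^{-2})$. On $\R$ it equals $P\psi\cdot\overline{Q\psi}$. This is the complex form of the Hardy--Poincar\'e--Bertrand formula.
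\item[(H3)] \textbf{Sum rule.} If $\Sigma$ is tame in the upper half-plane and $O(|z|^{-1-\eps})$ at infinity, then $\int_\R\Sigma(x+i0)\,dx=0$.
\end{enumerate}

\subsection{Sum rules with three terms}

\begin{definition}
A \emph{balanced triple} consists of real angles $\phi_j$ and weights $m_j\geq0$ satisfying \eqref{eq:balanced}. It is \emph{non-degenerate} if the weights are not all zero and
\[
\phi_2-\phi_1<\pi,\qquad \phi_3-\phi_2<\pi,\qquad \phi_3-\phi_1>\pi .
\]
A \emph{configuration} is a family $(\eta_j,m_j)_{j=1}^3$, with $\eta_j\in\C$, such that $(p\IM\eta_j,m_j)_{j=1}^3$ is balanced.
\end{definition}

The vectors $m_je^{i\phi_j}$ are the consecutive sides of a possibly degenerate triangle. In the non-degenerate case, the angles determine the weights up to a positive factor:
\begin{equation}\label{eq:sines}
m_1:m_2:m_3=\sin(\phi_3-\phi_2):\sin(\phi_1-\phi_3):\sin(\phi_2-\phi_1).
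\end{equation}
Every non-zero configuration is a limit of non-degenerate ones, after changing $\eta_j$ if $m_j=0$. Thus \eqref{eq:main} is a supremum over three complex numbers.

\begin{lemma}[Test functions]\label{lem:test}
Fix a non-degenerate configuration. There is a positive $\omega\in L^1(\R)$ with the following property. Let $x_1\in\R$ and $x_2=x_1+1$, and put $I_1=(-\infty,x_1)$, $I_2=(x_1,x_2)$, $I_3=(x_2,\infty)$. Then $\int_{I_j}\omega(x-x_1)\,dx=m_j$, and some $\psi\in L^p_\beta$ satisfies
\[
(P\psi,Q\psi)=h\cdot(e^{\eta},e^{-\eta}),\qquad |h(x)|^p|x|^\beta=\omega(x-x_1),
\]
where $\eta=\eta_j$ on $I_j\cap(0,\infty)$ and $\eta=\eta_j-i\pi\beta/p$ on $I_j\cap(-\infty,0)$.
\end{lemma}

\begin{proof}
For $j=1,2$, put $\lambda_j=i(\eta_{j+1}-\eta_j)/\pi$ and $\kappa_j=-p\RE\lambda_j=(\phi_{j+1}-\phi_j)/\pi$. Then $0<\kappa_j<1$ and $\kappa_1+\kappa_2>1$, so $\omega(x)=|x|^{-\kappa_1}|x-1|^{-\kappa_2}$ is integrable. With principal branches, set
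\[
\Xi(z)=z^{-\beta/p}(z-x_1)^{\lambda_1}(z-x_2)^{\lambda_2},\qquad
\psi(x)=e^{\eta_3}\Xi(x+i0)+e^{-\eta_3}\Xi(x-i0).
\]
Since $0<(1+\beta)/p<1$, the function $\Xi$ is tame in both half-planes. By (H1), the two terms of $\psi$ are $P\psi$ and $Q\psi$. We have $(t\pm i0)^\lambda=|t|^\lambda e^{\pm i\pi\lambda}$ for $t<0$, and $i\pi\lambda_j=\eta_j-\eta_{j+1}$. This gives the stated form of $(P\psi,Q\psi)$, with $h=|x|^{-\beta/p}|x-x_1|^{\lambda_1}|x-x_2|^{\lambda_2}$.

The function $e^{i\phi_3}(z-x_1)^{-\kappa_1}(z-x_2)^{-\kappa_2}$ has boundary values $e^{i\phi_j}\omega(x-x_1)$ on $I_j$. By (H3),
\[
\sum_{j=1}^3e^{i\phi_j}\int_{I_j}\omega(x-x_1)\,dx=0 .
\]
By \eqref{eq:sines}, these three integrals are proportional to the $m_j$. They do not depend on $x_1$, so it remains only to multiply $\psi$ and $\omega$ by constants.
\end{proof}

\subsection{Concave majorants}

\begin{definition}
A \emph{sinusoid} is a function $\phi\mapsto\RE(ce^{i\phi})$ with $c\in\C$. A continuous $u:\R\to\R$ is \emph{trigonometrically convex} if, for every $\phi_0$, the function $re^{i\phi}\mapsto ru(\phi)$ is convex on the closed half-plane $\{r\ge0,\ \phi_0\le\phi\le\phi_0+\pi\}$. We then call $-u$ \emph{trigonometrically concave}. For continuous $u$ of period $\pi p$, we write
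\[
u[\zeta]:=|\zeta|^{p/2}\,u\!\left(\tfrac p2\arg\zeta\right),\qquad u[0]:=0 .
\]
This is a single-valued continuous function of $\zeta\in\C$.
\end{definition}

Majorants of this kind underlie \cite{Pichorides,HKV}, and the equivalence between conjugate function inequalities and the existence of majorants is due to Cole \cite{Gamelin}. The next lemma constructs a majorant from three-term inequalities alone.

\begin{lemma}[Envelope]\label{lem:envelope}
Let $v$ be continuous with period $\pi p$. Suppose that, for some $\eps>0$, every balanced triple satisfies $\sum m_jv(\phi_j)\le-\eps\sum m_j$. Define $U(\phi)$ as the supremum of $m_1v(\alpha_1)+m_2v(\alpha_2)$ over all
\begin{equation}\label{eq:pair}
\alpha_1\le\phi\le\alpha_2<\alpha_1+\pi,\qquad m_1,m_2\ge0,\qquad m_1e^{i\alpha_1}+m_2e^{i\alpha_2}=e^{i\phi}.
\end{equation}
Then $U$ is finite, trigonometrically concave and $\pi p$-periodic, and $U\ge v$.
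\end{lemma}

\begin{proof}
The last two assertions are clear. Fix $\phi$. For $\zeta\in\C$, let $W(\zeta)$ be the supremum of $\sum m_jv(\alpha_j)$ over all finite families with $m_j\geq0$, $|\alpha_j-\phi|\le\pi$ and $\sum m_je^{i\alpha_j}=\zeta$.

For fixed angles, the admissible weights form a polyhedron defined by two real equations. The extreme rays of its recession cone have at most three non-zero entries. They are therefore balanced triples, on which our linear functional is negative. So the functional is maximal at a vertex, where the vectors $e^{i\alpha_j}$ with $m_j>0$ are linearly independent over $\R$. It follows that $W(0)=0$ and $W(e^{i\phi})=U(\phi)$.

The function $W$ is superadditive and positively homogeneous, and $W(\zeta)\ge-\|v\|_\infty|\zeta|$. Since $W(\zeta)+W(-\zeta)\le W(0)=0$, it is finite, hence concave on $\C$. A supporting linear functional at $e^{i\phi}$ gives a sinusoid $L$ with
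\[
L(\phi)=U(\phi),\qquad L\ge v\ \text{ on }[\phi-\pi,\phi+\pi].
\]
In particular, the amplitude of $L$ is at most $\|v\|_\infty$.

Adding the angle $\phi\pm\pi$ with weight $1$ to a pair \eqref{eq:pair} produces a balanced triple. Hence $U(\phi)+v(\phi\pm\pi)\le-\eps$, that is, $L(\phi\pm\pi)\ge v(\phi\pm\pi)+\eps$. By uniform continuity, there is $\delta>0$, independent of $\phi$, such that $L\ge v$ on $[\phi-\pi-\delta,\phi+\pi+\delta]$. Consequently
\[
U(\phi')\le L(\phi')\quad\text{for }|\phi'-\phi|\le\delta,\qquad\text{with equality at }\phi'=\phi .
\]
Exchanging $\phi$ and $\phi'$ shows that $U$ is Lipschitz. Moreover, $re^{i\phi}\mapsto rU(\phi)$ is touched locally from above by a linear function at each non-zero point. It is therefore concave on every half-plane.
\end{proof}

\subsection{A sum rule in the form of an inequality}
The product $F$ in (H2) may have zeros, and its argument need not stay in a short interval. The next proposition takes the place of (H3) in this situation. Its proof was suggested by the fact that a taut string in a polygon is shortest for all norms at once \cite{HS}. Here the surface has cone points, and the integrand may be negative and depends on a lifted tangent angle.

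\begin{proposition}[Taut string]\label{prop:string}
Let $u_0,u_1$ be trigonometrically convex and $\pi p$-periodic, with $u_0+u_1\ge0$. Let $G$ be continuous on the strip $0\le\IM w\le\pi$, analytic inside, and $O(e^{-\eps|\RE w|})$ for some $\eps>0$. Then
\[
\int_\R u_0[G(s)]\,ds+\int_\R u_1[G(s+i\pi)]\,ds\ge0 .
\]
\end{proposition}

\begin{proof}
Assume $G\not\equiv0$, and give the open strip the metric $d\ell=|G|^{p/2}|dw|$. Away from the zeros of $G$, each branch of $\Gamma=\int G^{p/2}dw$ is a local isometry to the Euclidean plane. We call a path \emph{straight} if it is a line segment in these charts. Near a zero $q$ of order $n$, each branch has the form
\begin{equation}\label{eq:cone}
\Gamma(w)=c+(w-q)^{1+np/2}h(w),\qquad h\text{ analytic},\quad h(q)\neq0 .
\end{equation}
So $q$ is a cone point of angle $2\pi(1+np/2)>2\pi$.

\smallskip\noindent\emph{Step 1: reduction to a polygon.}
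For a path $\gamma$ with tangent angle $\vartheta_\gamma\in(-\pi/2,\pi/2)$, put
\[
J_u(\gamma)=\int_\gamma u\!\left(\tfrac p2\arg G+\vartheta_\gamma\right)d\ell .
\]
Take $0<t_0<\pi/2<t_1<\pi$ and $R>0$. For $j=0,1$, let $\gamma_j$ be the broken line through
\[
A=-R-1+i\pi/2,\qquad -R+it_j,\qquad R+it_j,\qquad B=R+1+i\pi/2 .
\]
For generic $t_0,t_1,R$, these paths avoid the zeros of $G$. It suffices to prove
\begin{equation}\label{eq:bigon}
J_{u_0}(\gamma_0)+J_{u_1}(\gamma_1)\ge0,
\end{equation}
since we may then let $R\to\infty$, $t_0\to0$ and $t_1\to\pi$.

Subdivide both paths finely, and replace each piece by the straight path with the same endpoints. As the mesh tends to zero, positions and tangent angles converge uniformly. We may therefore assume that $\gamma_0,\gamma_1$ consist of finitely many straight edges. They remain graphs over the real axis, with $\gamma_0$ below $\gamma_1$ except at $A$ and $B$. Let $X$ be the closed region between them. Let $V$ be the finite set consisting of their vertices, including $A$ and $B$, and the zeros of $G$ in $X$.

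\smallskip\noindent\emph{Step 2: shortest paths.}
In its intrinsic metric, $X$ is compact and simply connected. It is locally a Euclidean cone over an interval or over a circle of length at least $2\pi$. Such cones are CAT(0), and a complete, simply connected length space that is locally CAT(0) is CAT(0) \cite[II.3.14, II.4.1]{BH}. Hence each $w\in X$ is joined to $A$ by a unique shortest path $\sigma_w:[0,1]\to X$ of constant speed, with $\sigma_w(0)=A$, and $\sigma_w$ depends continuously on $w$ in the uniform topology \cite[II.1.4]{BH}. For $w\ne A$, this path is injective and is straight away from $V$.

For $w\in X\setminus V$, define
\[
\vartheta(w)=\lim_{t\uparrow1}\arg\bigl(w-\sigma_w(t)\bigr),
\]
using the branch that is continuous in $t\in[0,1)$ and lies in $(-\pi/2,\pi/2)$ at $t=0$. This is a determination of the final tangent angle of $\sigma_w$.

The function $\vartheta$ is continuous on $X\setminus V$. Indeed, let $w_n\to w\notin V$. For $t$ near $1$, the paths $\sigma_{w_n}$ are segments in one chart, so they converge in $C^1$ there. For the remaining $t$, the distance $|w-\sigma_w(t)|$ is bounded below. Thus the directions of $w_n-\sigma_{w_n}(t)$ converge uniformly on $[0,1)$, and so do their chosen arguments.

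Put $\phi(w)=\frac p2\arg G(w)+\vartheta(w)$, a continuous function from $X\setminus V$ to $\R/\pi p\mathbb Z$. Initial arcs of shortest paths are shortest paths, so $\phi$ is constant on each piece of $\sigma_w$ that avoids $V$. Define
\[
D_u(w)=\int_{\sigma_w}u(\phi)\,d\ell=\operatorname{dist}(A,w)\int_0^1u\bigl(\phi(\sigma_w(t))\bigr)\,dt,\qquad D_u(A)=0 .
\]
By dominated convergence, $D_u$ is continuous on all of $X$.

\smallskip\noindent\emph{Step 3: comparison along an edge.}
Let $u=u_0$, and let $e$ be an edge of $\gamma_0$, with tangent angle $\vartheta_e$. Fix a branch of $\arg G$ along $e$, and a corresponding branch of $\Gamma$. Then $\phi_e:=\frac p2\arg G+\vartheta_e$ is a real constant, and $\phi(w)$ is a real number for $w$ in the interior of $e$. We claim that
\begin{equation}\label{eq:window}
\phi_e-\pi\le\phi(w)\le\phi_e .
\end{equation}
The path $\sigma_w$ arrives from the upper side of $e$, so $\vartheta(w)\in[\vartheta_e-\pi,\vartheta_e]$ modulo $2\pi$. No point of $X$ lies directly below $w$, so $w-\sigma_w(t)$ never points vertically upwards. Hence $\vartheta(w)\in[-3\pi/2,\pi/2]$. Since $|\vartheta_e|<\pi/2$, these two facts give \eqref{eq:window}.

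Let $\hat u(re^{i\phi})=ru(\phi)$ on the half-plane $\phi_e-\pi\le\phi\le\phi_e$. This function is convex and homogeneous, hence subadditive. Let $q$ be the last point of $V$ on $\sigma_w$. Continue $\Gamma$ backwards along $\sigma_w$, and let $c$ be its limit at $q$. Then $\Gamma(w)-c=\operatorname{dist}(q,w)e^{i\phi(w)}$, so \eqref{eq:window} gives
\[
D_u(w)=D_u(q)+\hat u(\Gamma(w)-c).
\]
Only countably many pairs $(q,c)$ occur. This foll from \eqref{eq:cone} and the fact that $\Gamma$ has countably many germs at any regular point.

Parametrize $e$ by arc length $\ell$, and put $E(\ell)=D_u(w(\ell))-u(\phi_e)\ell$. If $\ell<\ell'$ give the same pair $(q,c)$, subadditivity yields
\[
D_u(w(\ell'))-D_u(w(\ell))\le\hat u\bigl((\ell'-\ell)e^{i\phi_e}\bigr)=u(\phi_e)(\ell'-\ell),
\]
so $E(\ell')\le E(\ell)$. Suppose the final value of $E$ exceeded its initial value. Since $E$ is continuous, the first times at which it reaches the intermediate levels form an uncountable set on which $E$ is strictly increasing. Two of these times would give the same pair $(q,c)$, a contradiction. So the increment of $D_u$ along $e$ is at most $J_u(e)$.

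\smallskip\noindent\emph{Step 4: conclusion.}
Summing over the edges gives $D_{u_0}(B)\le J_{u_0}(\gamma_0)$. On $\gamma_1$ the same argument applies, with $\phi_e\le\phi(w)\le\phi_e+\pi$ in place of \eqref{eq:window}, and gives $D_{u_1}(B)\le J_{u_1}(\gamma_1)$. Finally,
\[
D_{u_0}(B)+D_{u_1}(B)=\int_{\sigma_B}(u_0+u_1)(\phi)\,d\ell\ge0,
\]
which proves \eqref{eq:bigon}.
\end{proof}

\section{Applications to norms of singular integral operators}

\subsection{Norms and essential norms}\label{subsec:norms}
Let $\Phi_\pm:\C^2\to\R$ be continuous, with $\Phi_\pm(\lambda f,\lambda g)=|\lambda|^p\Phi_\pm(f,g)$ for all $\lambda\in\C$. Put
\[
\Psi_+(\eta)=\Phi_+(e^\eta,e^{-\eta}),\qquad
\Psi_-(\eta)=\Phi_-(e^{\eta-i\pi\beta/p},e^{-\eta+i\pi\beta/p}).
\]
We bound $\Phi_\pm$ by functions of the single variable $f\bar g$, a device due to Hollenbeck and Verbitsky \cite{HV}.

\begin{proposition}[Three terms suffice]\label{prop:three}
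The following are equivalent.
\begin{enumerate}
\item[(i)] $\int_\R\Phi_{\sgn x}(P\psi,Q\psi)\,|x|^\beta dx\le0$ for every $\psi\in L^p_\beta$.
\item[(ii)] For every configuration and every $k\in\{0,1,2,3\}$,
\[
\sum_{j\le k}m_j\Psi_-(\eta_j)+\sum_{j>k}m_j\Psi_+(\eta_j)\le0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (i). By continuity, it suffices to prove (ii) for non-degenerate configurations. The function in Lemma \ref{lem:test} gives
\[
\sum_{j=1}^3\int_{I_j}\Psi_{\sgn x}(\eta_j)\,\omega(x-x_1)\,dx\le0 .
\]
Take $x_1=0$ for $k=1$ and $x_2=0$ for $k=2$. Let $x_1\to+\infty$ for $k=0$ and $x_1\to-\infty$ for $k=3$.

Now assume (ii). Applying it with $k=0$ and $k=3$ to the two points $\eta$ and $i(\IM\eta+\pi/p)$, with equal weights, shows that $\Psi_\pm$ are bounded above. For $\eps>0$, the functions
\[
v_\pm(\phi)=\max_{\xi\in\R}\bigl\{\Psi_\pm(\xi+i\phi/p)-2\eps\cosh p\xi\bigr\}
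\]
are therefore finite, continuous and $\pi p$-periodic. Every balanced triple satisfies
\begin{equation}\label{eq:strict}
\sum_{j\le k}m_jv_-(\phi_j)+\sum_{j>k}m_jv_+(\phi_j)\le-2\eps\sum_jm_j\qquad(0\le k\le3).
\end{equation}
By the cases $k=0$ and $k=3$, Lemma \ref{lem:envelope} provides envelopes $U_\pm\geq v_\pm$. We claim that
\begin{equation}\label{eq:join}
U_+(\phi)+U_-(\phi-\pi)\le0\qquad(\phi\in\R).
\end{equation}

Take angles $\alpha_1,\alpha_2$ as in \eqref{eq:pair} for $\phi$, and angles $\alpha_1',\alpha_2'$ as in \eqref{eq:pair} for $\phi-\pi$. Choose sinusoids $L_\pm$ with $L_+(\alpha_j)=v_+(\alpha_j)$ and $L_-(\alpha_j')=v_-(\alpha_j')$. We must show that the sinusoid $L(t)=L_+(t)+L_-(t-\pi)$ is non-positive at $t=\phi$. The interval
\[
[\alpha_1,\alpha_2]\cap[\alpha_1'+\pi,\alpha_2'+\pi]
\]
contains $\phi$ and is shorter than $\pi$, so it is enough to check its endpoints. At an endpoint $t=\alpha_j'+\pi$, we have $\alpha_j'<\alpha_1\le\alpha_2<\alpha_j'+2\pi$. Writing $e^{it}$ as a non-negative combination of $e^{i\alpha_1}$ and $e^{i\alpha_2}$ exhibits $L(t)$ as the left side of \eqref{eq:strict} with $k=1$. At an endpoint $t=\alpha_j$, the triple $(\alpha_1',\alpha_2',\alpha_j)$ works in the same way with $k=2$. This proves \eqref{eq:join}.

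If $(f,g)=\lambda(e^\eta,e^{-\eta})$, then $f\bar g=|\lambda|^2e^{2i\IM\eta}$. Hence, for $fg\neq0$ and then by continuity for all $f,g$,
\begin{align*}
\Phi_+(f,g)-\eps(|f|^p+|g|^p)&\le U_+[f\bar g],\\
\Phi_-(f,g)-\eps(|f|^p+|g|^p)&\le U_-[e^{2\pi i\beta/p}f\bar g].
\end{align*}
Let $\psi\in C_c^\infty(\R)$, take $F$ from (H2), and put
\[
G(w)=e^{2(1+\beta)w/p}F(e^w),\qquad u_0(\phi)=-U_+(\phi),\qquad u_1(\phi)=-U_-(\phi-\pi).
\]
Since $0<(1+\beta)/p<1$, the function $G$ decays exponentially at both ends of the strip. Substituting $x=\pm e^s$, we obtain
\begin{multline*}
\int_\R\bigl\{\Phi_{\sgn x}(P\psi,Q\psi)-\eps(|P\psi|^p+|Q\psi|^p)\bigr\}|x|^\beta dx\\
\le-\int_\R u_0[G(s)]\,ds-\int_\R u_1[G(s+i\pi)]\,ds .
\end{multline*}
The right side is non-positive by \eqref{eq:join} and Proposition \ref{prop:string}. Let $\eps\to0$. The integral in (i) is continuous in $\psi\in L^p_\beta$, so (i) follows by density.
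\end{proof}

\begin{theorem}[Exact norm]\label{thm:norm}
Let $a,b$ take the complex values $a_+,b_+$ on $(0,\infty)$ and $a_-,b_-$ on $(-\infty,0)$. The norm $N=N_{p,\beta}(a_+,b_+;a_-,b_-)$ of $aP+bQ$ on $L^p_\beta$ is given by
\begin{equation}\label{eq:N}
N^p=\max_{0\le k\le3}\ \sup\frac{\sum_{j=1}^3m_j\,|a_je^{\eta'_j}+b_je^{-\eta'_j}|^p}{\sum_{j=1}^3m_j\,|e^{\eta'_j}+e^{-\eta'_j}|^p}.
\end{equation}
Here the supremum is over all configurations $(\eta_j,m_j)$ with non-zero denominator, and
\[
(a_j,b_j,\eta_j')=\begin{cases}(a_-,b_-,\eta_j-i\pi\beta/p),&j\le k,\\ (a_+,b_+,\eta_j),&j>k.\end{cases}
\]
In particular, \eqref{eq:main} holds.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:three} to $\Phi_\pm(f,g)=|a_\pm f+b_\pm g|^p-C^p|f+g|^p$. It shows that $N\le C$ if and only if every numerator in \eqref{eq:N} is at most $C^p$ times its denominator. Taking $C=N<\infty$, we see that the numerator vanishes whenever the denominator does, so such configurations may be omitted.
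\end{proof}

On the circle, let $P_\T$ be the projection onto the non-negative frequencies, and let $Q_\T=I-P_\T$. The essential norm of an operator is its distance from the compact operators.

\begin{theorem}[Essential norm]\label{thm:ess}
Let $a,b$ be piecewise continuous on $\T$, and write $a(t\pm)=\lim_{x\downarrow0}a(te^{\pm ix})$. Let $\varrho(t)=\prod_{k=1}^n|t-t_k|^{\beta_k}$, with distinct $t_k\in\T$ and $-1<\beta_k<p-1$. Put $\beta(t_k)=\beta_k$, and $\beta(t)=0$ elsewhere. Then, on $L^p(\T,\varrho\,|dt|)$,
\[
\|aP_\T+bQ_\T\|_{\mathrm{ess}}=\sup_{t\in\T}N_{p,\beta(t)}\bigl(a(t+),b(t+);a(t-),b(t-)\bigr).
\]
\end{theorem}

\begin{proof}
We use the localization of Simonenko and Krupnik (see \cite{Krupnik}). Let $T=aP_\T+bQ_\T$, and let $N(t)$ be the quantity under the supremum. Identify the arc $J=\{te^{ix}:|x|<\delta\}$ with $(-\delta,\delta)$. The operator of Theorem \ref{thm:norm} commutes with dilations, so its compression to $(-\delta,\delta)$ has norm $N(t)$ for every $\delta$.

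On $J$, the kernels of $P_\T$ and $P$ differ by a bounded function, which contributes $O(\delta)$ to the norm. As $x\to0$, the coefficients tend to their one-sided limits, and $\varrho(te^{ix})/|x|^{\beta(t)}$ tends to a positive constant. Thus $\|1_JT1_J\|\to N(t)$ as $\delta\to0$. For compact $K$ we have $\|1_JK\|\to0$, and hence $\|T+K\|\ge N(t)$.

Conversely, let $C>\sup_tN(t)$. Cover $\T$ by finitely many open arcs $J_i$ with $\|1_{J_i}T1_{J_i}\|\le C$. Choose continuous $\chi_i\ge0$, supported in $J_i$, with $\sum\chi_i^p=1$. Commutators of $P_\T$ with continuous functions are compact \cite{GKbook}, so $T$ differs from $T'=\sum\chi_i^{p-1}T\chi_i$ by a compact operator. H\"older's inequality for the finite sum gives
\[
\|T'\psi\|^p\le\sum_i\|1_{J_i}T\chi_i\psi\|^p\le C^p\sum_i\|\chi_i\psi\|^p=C^p\|\psi\|^p.\qedhere
\]
\end{proof}

\begin{remark}
For constant $a,b$, formula \eqref{eq:main} also gives the norm on unweighted $L^p(\T)$. Theorem \ref{thm:ess} is the lower bound. The upper bound is de Leeuw's restriction theorem, applied to the multiplier translated by $1/2$.
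\end{remark}

\begin{remark}
Proposition \ref{prop:three} is not limited to linear operators. Replacing the summands in the numerator of \eqref{eq:main} by $m_j(2\cosh(s\RE\eta_j))^{p/s}$ gives the $p$th power of the best constant in
\[
\|(|P\psi|^s+|Q\psi|^s)^{1/s}\|_p\le C\|\psi\|_p
\]
on the line, for every $s>0$. This family of inequalities is studied in \cite{HV2}.
\end{remark}

\subsection{Two terms or three}\label{subsec:two}
From now on the coefficients are constant and $\beta=0$. In a configuration with exactly two positive weights, those weights are equal, and the two points are $\eta$ and $\eta-\tau$ with $\IM\tau=\pi/p$. The addition formula gives
\[
\begin{pmatrix}\sinh\eta\\ \sinh(\eta-\tau)\end{pmatrix}
=M(\tau)\begin{pmatrix}\cosh\eta\\ \cosh(\eta-\tau)\end{pmatrix},\qquad
M(\tau)=\frac1{\sinh\tau}\begin{pmatrix}\cosh\tau&-1\\1&-\cosh\tau\end{pmatrix}.
\]
The matrix $M(\tau)$ is the Mellin symbol of $iH=P-Q$. So for $c_0I+c_1iH$, restricting \eqref{eq:main} to two terms yields the \emph{symbol norm}
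\[
\sup_{\IM\tau=\pi/p}\|c_0I+c_1M(\tau)\|_{\ell^p\to\ell^p}.
\]

\begin{proposition}[The symbol does not give the norm]
Let $1<p<2$, $\delta=\sin(\pi/p)$ and $h=1/(2|\cos(\pi/p)|)$. The operator $I+i\delta H$ has symbol norm at most $1+h+\sqrt{1+h^2}$, while
\[
\|I+i\delta H\|_{L^p\to L^p}^p\ge1+\frac{\delta^p}{|\cos(\pi p/2)|}.
\]
For $p=1.01$, the symbol norm is less than $2.62$ and the norm exceeds $2.88$.
\end{proposition}

\begin{proof}
For the lower bound, take $(\eta_j)=(-i\pi/2,0,i\pi/2)$ and $(m_j)=(1,2|\cos(\pi p/2)|,1)$ in \eqref{eq:main}.

For $\IM\tau=\pi/p$, we have $|\sinh\tau|\ge\delta$. Also $\delta\coth\tau$ lies on a circle of radius $h$ whose centre is purely imaginary and has modulus at most $h$. So every row and column of $I+\delta M(\tau)$ has absolute sum at most $1+h+\sqrt{1+h^2}$, and this bounds the $\ell^p$ norm.
\end{proof}

In this example $ab>0$. For real coefficients with $ab\le0$, two terms are enough.

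\begin{theorem}[Closed form]\label{thm:closed}
Formula \eqref{eq:closed} holds for $1<p<\infty$ and $-1\le\mu\le1$.
\end{theorem}

The right side of \eqref{eq:closed} is a classical lower bound (see \cite{GKbook,Krupnik}); the upper bound is the new part.

\begin{proof}
By duality, the reflection $x\mapsto-x$ and continuity, we may assume $1<p<2$ and $0<\mu<1$. Let $C$ be the right side of \eqref{eq:closed}, and put
\[
a=\mu+1,\quad b=\mu-1,\quad d=1-\mu^2,\quad k=\tfrac2p-1,\quad y_*=\tfrac\pi{2p}.
\]
Let $\Phi(f,g)=|af+bg|^p-C^p|f+g|^p$. For $\eta=\xi+iy$, we have $\Psi(\eta):=\Phi(e^\eta,e^{-\eta})=A^{p/2}-C^pB^{p/2}$, where
\[
A=a^2e^{2\xi}+b^2e^{-2\xi}-2d\cos2y,\qquad B=e^{2\xi}+e^{-2\xi}+2\cos2y .
\]
Since $C>a>|b|$, the function $V(y)=\max_\xi\Psi(\xi+iy)$ is well defined. It is even and $\pi$-periodic. Every maximizer has $\xi>0$, because $\Psi(\xi+iy)>\Psi(-\xi+iy)$ for $\xi>0$, and $\Psi_\xi>0$ at $\xi=0$.

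Let $\xi>0$ and $0\le y\le\pi/2$. The point $\eta$ is determined by $\mu+\tanh\eta=re^{i\theta}$, where $0\le\theta<\pi/2$ and $r^2=A/B$. On the line $y=y_*$, the number $\mu+\tanh\eta$ traces the upper arc of the circle with centre $\mu-i\cot(\pi/p)$ and radius $\csc(\pi/p)$. Its largest modulus there is $C$, attained at some $\eta_*$. Hence $V(y_*)=0$, and the two points $\bar\eta_*,\eta_*$ in \eqref{eq:main} show that the norm is at least $C$.

\smallskip\noindent\emph{Critical points.} Put
\[
m=C^pr^{2-p},\qquad \sigma=\frac p2\log\frac rC,\qquad
t=\frac{m-d}{2\sqrt m}=\sqrt d\,\sinh\Bigl(k\sigma+\log\frac C{\sqrt d}\Bigr).
\]
The equation $\Psi_\xi=0$ reads $r^p(\mu+dr^{-1}\cos\theta)=C^p(r\cos\theta-\mu)$, that is,
\begin{equation}\label{eq:crit}
t\cos\theta=\mu\cosh\sigma .
\end{equation}
So a critical point is determined by $\sigma$. It has $t\geq\mu$, and therefore $m\ge a^2$.

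The complex Hessian of $\Phi$ in the holomorphic variables $(f,\bar g)$ is a negative multiple of
\begin{equation}\label{eq:levi}
\begin{pmatrix}m-a^2&\gamma\\ \bar\gamma&m-b^2\end{pmatrix},\qquad|\gamma|=k\,|m+de^{-2i\theta}|.
\end{equation}
This matrix has determinant $4m\Delta$, where
\[
\Delta=(1-k^2)t^2-\mu^2-k^2d\cos^2\theta .
\]
In the holomorphic coordinates $f=e^{z_2+z_1}$, $\bar g=e^{z_2-z_1}$, we have $\Phi=e^{p\RE z_2}\Psi(\RE z_1+i\IM z_2)$. At a critical point, the complex Hessian in these coordinates is a positive multiple of
\begin{equation}\label{eq:levi2}
\begin{pmatrix}\Psi_{\xi\xi}&i\Psi_{\xi y}\\-i\Psi_{\xi y}&\Psi_{yy}+p^2\Psi\end{pmatrix}.
\end{equation}

If $\sigma\ge0$, then $t^2\geq\tan^2(\pi k/2)+\mu^2$, so
\begin{equation}\label{eq:pos}
\Delta\ge(1-k^2)\tan^2\frac{\pi k}2-k^2>0,
\end{equation}
because $\sin(\pi k/2)>k$. Then \eqref{eq:levi} is positive definite, and so $\Psi_{\xi\xi}<0$. If $\sigma\le0$, then $r^2\le m$. Using $A_\xi=mB_\xi$, we again find
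\[
\frac{\Psi_{\xi\xi}}{\frac p2A^{p/2-1}}=4(a^2-m)e^{2\xi}+4(b^2-m)e^{-2\xi}+\Bigl(1-\frac p2\Bigr)\frac{m(r^2-m)B_\xi^2}{A}<0 .
\]
Thus each $y$ has exactly one critical point with $\xi>0$, and $V$ is smooth. The corresponding value $\sigma(y)$ is continuous and injective on $[0,\pi/2]$. At $y=0$ we have $r<a<C$, so $\sigma(0)<0=\sigma(y_*)$, and $\sigma$ is increasing.

\smallskip\noindent\emph{One change of sign.}
The determinant of \eqref{eq:levi2} equals $\Psi_{\xi\xi}(V''+p^2V)$. So $V''+p^2V<0$ exactly when $\Delta>0$. By \eqref{eq:crit}, this means
\[
\frac{t^2\bigl((1-k^2)t^2-\mu^2\bigr)}{\cosh^2\sigma}>k^2d\mu^2 .
\]
On the half-line where $t>\mu/\sqrt{1-k^2}$, the left side is log-concave in $\sigma$, since $\sinh^2s-\sinh^2s_1=\sinh(s-s_1)\sinh(s+s_1)$. The inequality therefore holds on an interval. In view of \eqref{eq:pos}, there is $y_1\in[0,y_*)$ such that $V''+p^2V$ is non-negative on $[0,y_1)$ and negative on $(y_1,\pi/2]$.

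Put $c=V'(y_*)/p$ and $E(y)=V(y)+c\cos py$, so that $E(y_*)=E'(y_*)=0$. Then
\[
E(y)=\frac1p\int_{y_*}^y\sin\bigl(p(y-s)\bigr)\,(V''+p^2V)(s)\,ds\le0\qquad(y_1\le y\le\pi/2).
\]
The interval $[-y_1,y_1]$ is shorter than $\pi/p$, and $E''+p^2E\ge0$ in its interior. By the maximum principle, $E\le0$ there too. Hence $V(y)\le-c\cos py$ for $|y|\le\pi/2$. Since $\sigma(\pi/2)>0$, we have $V(\pi/2)>0$, which forces $c>0$.

Let $u(\phi)=c\cos\phi$ for $|\phi|\le\pi p/2$, extended with period $\pi p$. Its derivative jumps upwards at the junctions, so $u$ is trigonometrically convex. In particular $u(\phi)+u(\phi-\pi)\ge0$. We have shown that $\Phi(f,g)\le-u[f\bar g]$. Proposition \ref{prop:string}, with $u_0=u$, $u_1=u(\cdot-\pi)$ and $G(w)=e^{2w/p}F(e^w)$, now gives $\int_\R\Phi(P\psi,Q\psi)\,dx\le0$ for $\psi\in C_c^\infty(\R)$. So the norm is at most $C$.
\end{proof}

The three-term sum rule \eqref{eq:balanced} thus determines the norms in both Problems \ref{prob:1} and \ref{prob:2}. The general answer is a finite-dimensional supremum, as is the answer for $|a|=|b|$ in \cite{HKV}. We have not found the full set of $(a,b,p)$ for which two terms suffice. Matrix coefficients and contours with corners also lie outside our argument, which depends on reducing the problem to one analytic function.

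\end{document}
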